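\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ess}{\hat\mu_{\mathrm{ess}}}
\newcommand{\ov}{\overline}

\title{The locus of small points on subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\sc Résumé.} Soit $V$ une sous-variété transverse d'une variété abélienne
quelconque sur $\Qb$, d'indice d'obstruction $\omega$. Les points de $V$ de hauteur au
plus $c/\omega$ sont situés sur un diviseur de degré $O(\omega\log\omega)$ qui ne
contient pas $V$. Le seuil est optimal, et le degré l'est au logarithme près.

\medskip

{\sc Abstract.} Let $V$ be a transverse subvariety, with obstruction index $\omega$, of
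an arbitrary abelian variety over $\Qb$. The points of $V$ of height at most $c/\omega$
lie on a divisor of degree $O(\omega\log\omega)$ which does not contain $V$. The
threshold is optimal, and so is the degree, up to the logarithm. On a subvariety of
dimension $d$ defined in degree $\delta$ in an abelian variety of dimension $g$, the
points of height at most $c/\delta$ lie in $O(\delta^g(\log\delta)^d)$ translates of
abelian subvarieties contained in it. The constants depend only on the dimension, the
degree and the Faltings height of the abelian variety.}

\section{Introduction}

The Bogomolov problem has two quantitative sides. One may ask below which height the
points of a subvariety cease to be Zariski dense. One may also ask how large their
Zariski closure is. We treat both questions together, on every abelian variety.

Let $A$ be an abelian variety of dimension $g\ge2$ over $\Qb$, with an ample symmetric
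line bundle $L$. Degrees and the Néron--Tate height $\hat h$ refer to $L$. For a closed
subset $X$ of $A$, put
\[ X(h)=\{x\in X(\Qb):\hat h(x)\le h\}. \]
A \emph{coset} is a translate of an abelian subvariety, possibly a point.

\begin{defn}
Let $V\subsetneq A$ be irreducible. It is \emph{transverse} if it lies in no coset other
than $A$. Its \emph{essential minimum} $\ess(V)$ is the infimum of the $h$ for which
$V(h)$ is Zariski dense in $V$. Its \emph{obstruction index} $\omega(V)$ is the least
degree of a hypersurface containing it.
\end{defn}

By the theorem of Ullmo and Zhang (\cite{Ul}, \cite{Zh98}), a transverse $V$ has
$\ess(V)>0$. David and Philippon gave a lower bound which is a negative power of
$\deg V$ (see \cite{DP02}), and conjectured the optimal power (see \cite{DP07}). In a
torus, Amoroso and David reached the expected order $1/\omega(V)$ up to logarithms
(see \cite{AD}). Galateau obtained a conditional abelian analogue:

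\begin{thm}[Galateau]\label{gal}
Suppose that $A$ has ordinary reduction at a set of primes of positive density. Then
every transverse $V\subsetneq A$ satisfies
\[ \ess(V)\ge \frac{c(A,L)}{\omega(V)}\,\bigl(\log(3\deg V)\bigr)^{-\lambda(g)}. \]
\end{thm}

This is proved in \cite{Ga1} in codimension at most $2$, where primes of $p$-rank $0$
are also allowed, and in \cite{Ga2} in any codimension. The statement gives no bound for
the closure of the small points. In a torus, Amoroso and Viada answered both questions
up to logarithms (see \cite{AV}):

\begin{thm}[Amoroso--Viada]\label{av}
Let $X\subsetneq\mathbb G_m^n$ be defined by equations of degree at most $\delta$. For
some $\theta\le C(n)\,\delta(\log3\delta)^{\lambda(n)}$, the points of $X$ of height
less than $1/\theta$ lie in translates of subtori $B_j\subset X$ with
$\sum_j\theta^{\dim B_j}\deg B_j\le\theta^n$.
\end{thm}

On abelian varieties, the counts of small points in \cite{DP02} involve large powers of
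the degree. Those of Gao, Ge and Kühne \cite{GGK} are uniform in $A$, but not explicit
in the degree. There are explicit uniform counts for a curve in its own Jacobian (see
\cite{Wi26} and its references). For torsion points alone, Galateau and Martínez
\cite{GM} obtained the optimal order in the degree by Galois theory.

\subsection*{Results}

Let $h_F(A)$ be the stable Faltings height, and put
\[ h_A=\max\{1,\ h_F(A),\ \log\deg A\}. \]
Below, $c(g)=(2g)^{-\kappa}$, where $\kappa$ is an absolute constant, and $C(g)$ depends
only on $g$. No hypothesis is made on the reductions of $A$ or on the codimension.

\begin{thm}\label{main}
Let $V\subsetneq A$ be transverse. The points $x\in V(\Qb)$ with
\[ \hat h(x)\le c(g)\,\frac{\deg A}{\omega(V)} \]
lie on an effective divisor which does not contain $V$ and has degree at most
\[ C(g)\,\max\{\omega(V),\deg A\}\,\bigl(h_A+\log\omega(V)\bigr). \]
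\end{thm}

In particular, Theorem \ref{gal} holds without its hypothesis and without its logarithm.
The same method gives the abelian form of Theorem \ref{av}, with no logarithm in the
threshold. For an integer $\delta\ge1$, say that a closed set is \emph{defined in degree
$\delta$} if it is a set-theoretic intersection of effective divisors numerically
equivalent to $\delta L$.

\begin{thm}\label{count}
Let $X\subsetneq A$ be defined in degree $\delta$, with irreducible components $X_i$.
Put $D=C(g)\,\delta\,(h_A+\log\delta)$. The irreducible components $B_j$ of the Zariski
closure of $X(c(g)/\delta)$ are cosets, and
\[ \sum_jD^{\dim B_j}\deg B_j\ \le\ \sum_iD^{\dim X_i}\deg X_i
\ \le\ (D/\delta)^{\dim X}\,\delta^g\deg A. \]
\end{thm}

Let $X^\circ$ be the complement in $X$ of its cosets of positive dimension. The small
points of $X^\circ$ and the maximal torsion cosets of $X$ are among the $B_j$. Hence:

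\begin{cor}\label{cor}
The number of points of $X^\circ$ of height at most $c(g)/\delta$, and the number of
maximal torsion cosets of $X$, are both at most
\[ \bigl(C(g)(h_A+\log\delta)\bigr)^{\dim X}\,\delta^g\deg A. \]
\end{cor}

\noindent\textbf{Remarks.} These bounds involve neither the height of the subvariety nor
any field of definition.

The exponents of $\omega(V)$ and $\delta$ cannot be improved. Fix a simple $A$ and a
smooth $V_1\in|3L|$ through the origin, and let $V_N=[N]^{-1}V_1$. This is a transverse
hypersurface defined in degree $3N^2$, with $\ess(V_N)=\ess(V_1)/N^2$. It contains the
$N^{2g}$ points of $A[N]$. Any divisor through these points has degree $\gg_{A,L}N^2$,
by Lelong's volume bound in disjoint balls of radius $\asymp1/N$.

So the thresholds are optimal up to a constant. The upper bounds are optimal up to the
factors $h_A+\log\omega(V)$ and $h_A+\log\delta$. We have not been able to remove these
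factors.

\subsection*{Plan of the article}

Section 2 bounds the essential minimum, using only the archimedean places. Section 3
shows that a subvariety with many small points has equations of small height. In
Section 4 these equations force a small section to vanish to high order at the small
points. Section 5 turns this multiplicity into a divisor of controlled degree, and ends
with a descent.

\subsection*{Constants}

In Section 2, the constants implied by $\ll$ are at most a fixed power of $2g$. From
Section 3 on, the implied constants and $C_1,C_2,C_3,C_4$ depend only on $g$.

\section{An archimedean key estimate}

We show that a transverse curve of small height is well distributed in $A(\mathbb C)$,
whereas a hypersurface of small degree stays away from half of $A(\mathbb C)$. The
comparison of measures on a product goes back to \cite{Ul} and \cite{Zh98}. The Hodge
index theorem was applied to self-products of a curve by Wilms \cite{Wi19}.

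\subsection{Adelic line bundles}

All objects are defined over a totally imaginary number field $K$, which we enlarge
freely. The absolute values $|\cdot|_v$ extend the usual ones of $\mathbb Q$, and
$n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Arithmetic intersection numbers are divided by
$[K:\mathbb Q]$.

We fix one complex embedding for each infinite place. In this section a function is a
family of functions indexed by these places, and $\int$ denotes the mean of the
corresponding integrals with weights $n_v$.

A class $N\in\mathrm{NS}(A)_{\mathbb R}$ has a symmetric rigidified representative. With
its canonical metrics, it gives an adelic class $\ov N$, which is nef if $N$ is. We use
the two theorems below. Their inequalities between intersection numbers are applied to
real classes by rational approximation.

\begin{thm}[Zhang \cite{Zh95}, \S1]\label{zhang}
Let $\ov N$ be a nef adelic line bundle, with $N$ ample, on an irreducible projective
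variety $W$ of dimension $d$. Let $\mu$ be the essential minimum of its height, and
$\eta(W)=\ov N^{d+1}/N^d$. Then
\[ \mu\le\eta(W)\le(d+1)\mu. \]
If $t<\eta(W)/(d+1)$ and $k$ is large, some nonzero $s\in H^0(W,N^k)$ satisfies
\[ h_W(s):=\sum_vn_v\log\sup_{x\in W(\mathbb C_v)}\|s(x)\|_v\le-kt. \]
\end{thm}

\begin{thm}[Hodge index theorem, Yuan--Zhang \cite{YZ}]
Let $Y$ be a smooth projective variety of dimension $e$. Let $\ov H$ be nef with $H$
ample, and let $\ov D$ be integrable with $D\cdot H^{e-1}=0$. Then
$\ov D^2\cdot\ov H^{e-1}\le0$.
\end{thm}

Multiply the archimedean metrics of $\ov D$ by $e^{-tF}$, where $F$ is a smooth real
function, and take the discriminant in $t$. This gives
\begin{equation}\label{hodge}
\Bigl(\int F\,c_1(\ov D)\,c_1(\ov H)^{e-1}\Bigr)^2\le
\bigl(-\ov D^2\cdot\ov H^{e-1}\bigr)\int dF\wedge d^cF\wedge c_1(\ov H)^{e-1}.
\end{equation}

\subsection{Differential forms on a transverse curve}

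In this paragraph and the next, $L$ may be replaced by any positive rational multiple.
Let $C$ be the normalization of a transverse curve in $A$, and let $h$ be larger than
its essential minimum.

At each infinite place, choose linear coordinates $z_1,\dots,z_g$ on $\mathrm{Lie}\,A$
such that, with $\alpha_{jl}=\frac i2dz_j\wedge d\bar z_l$,
\[ \int_C\alpha_{jl}=\delta_{jl},\qquad c_1(\ov L)=\sum_j\lambda_j\alpha_{jj},\qquad
\lambda_1\ge\dots\ge\lambda_g>0. \]
Let $p:\mathrm{Jac}(C)\to A$ be the induced surjection, and $\Theta$ the principal
polarization of the Jacobian. The form $\sum|z_j|^2$ is the Riemann form of the rational
polarization $\phi=(p\,\phi_\Theta^{-1}\hat p)^{-1}$. So the $\lambda_j$ are the
eigenvalues of $u=\phi^{-1}\phi_L$, and do not depend on the place.

Let $\lambda$ be one of them. For a suitable real polynomial $Q$, the symmetric
homomorphism $\phi\,Q(u)$ defines a class $M_\lambda\in\mathrm{NS}(A)_{\mathbb R}$ with
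\[ c_1(\ov M_\lambda)=\sum_{\lambda_j\ge\lambda}\alpha_{jj} \]
at every infinite place. Both $M_\lambda$ and $\lambda^{-1}L-M_\lambda$ are nef. The
degree $k_\lambda$ of $M_\lambda$ on $C$ is the number of terms in this sum. On $C$,
Theorem \ref{zhang} therefore gives
\begin{equation}\label{small}
\ov M_\lambda^2\le2k_\lambda h/\lambda.
\end{equation}
Let $\nu$ be the probability measure $c_1(\ov M_{\lambda_1})/k_{\lambda_1}$ on $C$, and
put $\mathcal E(F)=\int_CdF\wedge d^cF$.

\begin{lem}\label{forms}
Let $F$ be a smooth real function on $C$ with $|F|\le1$. For all $j,l$, with
$\lambda=\min(\lambda_j,\lambda_l)$,
\[ \Bigl|\int_CF\,(\alpha_{jl}-\delta_{jl}\nu)\Bigr|\ll
\bigl(h\,\mathcal E(F)/\lambda\bigr)^{1/4}. \]
\end{lem}

\begin{proof}
Put $\varepsilon=h\mathcal E(F)/\lambda$. The total variation of $\alpha_{jl}$ is at most
$1$, so we may assume $\varepsilon\le1$. Write $M=M_\lambda$, $k=k_\lambda$ and
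$\sigma=c_1(\ov M)|_C$.

First apply \eqref{hodge} on $C$ to $\ov D=\ov M/k-\ov M_{\lambda_1}/k_{\lambda_1}$. As
$\ov M-\ov M_{\lambda_1}$ is nef, we have $-\ov D^2\le2\ov M^2$. By \eqref{small},
\[ \Bigl|\int F\,(\sigma/k-\nu)\Bigr|\ll\varepsilon^{1/2}. \]

It remains to treat the forms $\beta_{ab}=\alpha_{ab}-\delta_{ab}\sigma/k$, for
$a,b\le k$. On $C\times C$, let $\ov S=\mathrm{pr}_1^*\ov M+\mathrm{pr}_2^*\ov M$. The
pull-backs of $\ov M$ by $(x,y)\mapsto x\pm y$ can be written $\ov S\pm\ov P$, and they
are nef. Put
\[ \ov H=2\ov S+\ov P,\qquad \ov D=\ov P+\frac1{2k}\ov S. \]
The class $H$ is ample. The curvature of $\ov P$ is
\[ \frac i2\sum_{a\le k}
\bigl(dz_a(x)\wedge d\bar z_a(y)+dz_a(y)\wedge d\bar z_a(x)\bigr). \]
Its product with $c_1(\ov S)$ vanishes, and its square is
$-2\sum_{a,b\le k}\alpha_{ab}(x)\wedge\alpha_{ba}(y)$. Hence
\[ c_1(\ov D)\wedge c_1(\ov H)=-2\sum_{a,b\le k}\beta_{ab}(x)\wedge\ov{\beta_{ab}(y)}. \]
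In particular $D\cdot H=0$. Now $\ov D$ is the difference of the nef classes
$\ov S+\ov P$ and $(1-\frac1{2k})\ov S$, so
\[ -\ov D^2\cdot\ov H\le2(\ov S+\ov P)\cdot\ov S\cdot\ov H\le12\,\ov S^3
=72k\,\ov M^2\ll h/\lambda. \]
Apply \eqref{hodge} to the function $F(x)F(y)$. Since $c_1(\ov H)\le3c_1(\ov S)$, the last
integral in \eqref{hodge} is at most $6k\,\mathcal E(F)$. We obtain
\[ \sum_{v\mid\infty}n_v\sum_{a,b\le k}\Bigl|\int_{C_v}F\beta_{ab}\Bigr|^2
\ll\varepsilon^{1/2}, \]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Comparison with the Haar measure}

Let $m$ be the Haar probability measure of $A(\mathbb C)$. Distances are taken for the
flat metric $\sum\lambda_j|dz_j|^2$, whose Kähler form is $c_1(\ov L)$. The point of the
next estimate is that it does not depend on the $\lambda_j$.

\begin{prop}\label{haar}
If $f$ is a $1$-Lipschitz real function on $A(\mathbb C)$ with $|f|\le1$, then
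\[ \Bigl|\int f\,d\nu-\int f\,dm\Bigr|\ll h^{1/6}. \]
\end{prop}

\begin{proof}
Let $\gamma$ be a standard complex Gaussian vector in the coordinates $z_j$, and put
$f_R(y)=\mathbb E\,f(y+\sqrt R\gamma)$. Then $f_R$ tends uniformly to $f$ as $R\to0$, and
to the mean of $f$ as $R\to\infty$. With $F_{jl}=R\,\partial_j\bar\partial_lf_R$, the heat
equation reads $R\,\partial_Rf_R=\sum_jF_{jj}$. Stokes' formula on $C$ gives
$\sum_{j,l}\int_CF_{jl}\alpha_{jl}=0$. Therefore
\[ \int f\,d\nu-\int f\,dm=\int_0^\infty\sum_{j,l}\Bigl(\int_CF_{jl}\,
(\alpha_{jl}-\delta_{jl}\nu)\Bigr)\frac{dR}R. \]
Gaussian integration by parts gives three expressions, in which $f$ is evaluated at
$y+\sqrt R\gamma$:
\[ F_{jl}=\mathbb E\bigl[(\bar\gamma_j\gamma_l-\delta_{jl})f\bigr]
=\sqrt R\,\mathbb E[\gamma_l\,\partial_jf]
=\sqrt R\,\mathbb E[\bar\gamma_j\,\bar\partial_lf]. \]
Put $\lambda=\min(\lambda_j,\lambda_l)$. Since $|\partial_jf|\le\sqrt{\lambda_j}$, we get
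$|F_{jl}|\le\min(1,\sqrt{\lambda R})$. One more integration by parts bounds the first
derivatives of $F_{jl}$ by $O(R^{-1/2})$. So its real and imaginary parts have energy
$\mathcal E\ll1/R$.

By the trivial bound and Lemma \ref{forms}, the term of index $(j,l)$ is
\[ \ll\min\bigl\{(\lambda R)^{1/2},\ (h/\lambda R)^{1/4}\bigr\}. \]
The integral of this minimum against $dR/R$ is $6h^{1/6}$.
\end{proof}

\subsection{The essential minimum}

\begin{prop}\label{min}
There is an absolute $\kappa_0>0$ such that, with $c_0(g)=(2g)^{-\kappa_0}$, every
transverse $V\subsetneq A$ satisfies $\ess(V)\ge c_0(g)\deg A/\omega(V)$.
\end{prop}

\begin{proof}
Let $Z\supset V$ be a hypersurface of degree $\omega(V)$.

\emph{Curves.} Suppose that $V$ is a curve. Both sides of the inequality are homogeneous
of degree $1$ in $L$. We may therefore rescale $L$ so that
\[ \frac{\mathrm{vol}(Z)}{\mathrm{vol}(A)}=\frac{g\deg Z}{\deg A}=\frac1{3000}, \]
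and we must show that $\ess(V)\gg1$.

Fix an infinite place. Let $\tilde Z$ be the preimage of $Z$ in $\mathrm{Lie}\,A$, and put
\[ \Phi(y)=\int_{\tilde Z}e^{-\pi|z-y|^2}\,d\mathrm{vol}(z), \]
with the norm given by $L$. The mean of $\Phi$ over $A(\mathbb C)$ is $1/3000$.

Let $z_0\in\tilde Z$. By Lelong's inequality, every ball centred at $z_0$ contains at
least as much volume of $\tilde Z$ as of a hyperplane through $z_0$. If
$|y-z_0|\le g^{-1/2}$, then $|z-y|^2\le(1+1/g)|z-z_0|^2+2$. Hence
\[ \Phi(y)\ge e^{-2\pi}(1+1/g)^{1-g}\ge e^{-2\pi-1}>1/1500. \]
So the points within distance $g^{-1/2}$ of $Z$ have Haar measure at most $1/2$.

The function $f=\min\{g^{-1/2},\mathrm{dist}(\cdot,Z)\}$ vanishes on $V$, and
$\int f\,dm\ge1/(2\sqrt g)$. Proposition \ref{haar} now gives $\ess(V)\gg1$.

\emph{Higher dimension.} Suppose that $d=\dim V\ge2$. Let $(s_j)$ be a basis of
$H^0(A,L^3)$, and consider $s=\sum\zeta_j[N]^*s_j$, where the $\zeta_j$ are roots of
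unity. By Bertini's theorem we may choose them so that $s$ cuts out an irreducible
divisor $V'$ on $V$, possibly with multiplicity.

This $V'$ is transverse. Indeed, let $M$ be the pull-back of an ample class on a nonzero
quotient of $A$. Then $M\cdot L^{d-2}\cdot V'$ is a positive multiple of
$M\cdot L^{d-1}\cdot V>0$.

The induction formula for heights gives $\eta(V')\le\eta(V)+h_V(s)/3N^2$, and $h_V(s)$ is
bounded above independently of $N$. By iteration and Theorem \ref{zhang}, for every
$\epsilon>0$ there is a transverse curve $C\subset V$ with
\[ \ess(C)\le\eta(V)+\epsilon\le g\,\ess(V)+\epsilon. \]
As $C\subset Z$, the first case applies.
\end{proof}

\section{Equations of small height}

Theorem \ref{zhang} provides sections which vanish at the small points of a subvariety,
but it says nothing about their degree. To control the degree, we first need equations
for the subvariety whose height does not depend on its own height.

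For a nonzero $s\in H^0(A,L^n)$, let $\|s\|_v$ be its supremum norm on
$A(\mathbb C_v)$, and put $h(s)=\sum_vn_v\log\|s\|_v$. If $s(x)\neq0$, then
\begin{equation}\label{product}
\sum_vn_v\log\|s(x)\|_v=-n\hat h(x).
\end{equation}
Taking $x$ torsion shows that $h(s)\ge0$.

\subsection{A basis of small sections}

We recall three facts from the theory of slopes.

\begin{itemize}
\item[(a)] \emph{Absolute Siegel lemma} (Zhang; see \cite{DP99}, \cite{GR}). A hermitian
bundle of rank $m\ge1$ and slope $\hat\mu$ has a nonzero vector over $\Qb$ of height at
most $-\hat\mu+\frac12\log m+1$.

\item[(b)] \emph{Moret-Bailly models} (\cite{Bo}, \S4.3). After enlarging $K$, the pair
$(A,L)$ has a semistable group model $(\mathcal A,\mathcal L)$ to which any given finite
set of points extends. On integral points, $\mathcal L$ induces the canonical metrics.
The lattice $H^0(\mathcal A,\mathcal L)$ does not depend on the model. For the $L^2$
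norms, its slope is
\[ -\tfrac12h_F(A)+\tfrac14\log h^0(A,L)+O(1). \]

\item[(c)] \emph{Comparison of norms} (\cite{Gau}, Proposition 4.7 and Lemma 4.16). With
the metrics given by the Riemann forms, $\widehat{\deg}\,t_{\mathcal A}^\vee\ll h_A$.
Replacing the $L^2$ norms on $H^0(A,L)$ by the supremum norms increases heights by
$O(h_A)$.
\end{itemize}

\begin{lem}\label{basis}
Let $n=N^2$ be a square. Then $H^0(A,L^n)$ has a basis $(e_i)$ such that $\|e_i\|_v$ is
independent of $i$ for each $v$, and $h(e_i)\ll h_A$.
\end{lem}

\begin{proof}
By (b), the elements of $H^0(\mathcal A,\mathcal L)$ have supremum norm at most $1$ at
the finite places. So (a), (b) and (c) give a nonzero $s\in H^0(A,L)$ with
$h(s)\ll h_A$. The section $[N]^*s$ of $L^n$ has the same norms.

An element of the theta group of $L^n$ multiplies the canonical metric at each place by a
constant. If it has finite order, it is therefore an isometry. Every element is a scalar
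multiple of one of finite order. Since the group acts irreducibly on $H^0(A,L^n)$
(\cite{Mu}), the images of $[N]^*s$ under the elements of finite order span this space.
\end{proof}

\subsection{Two geometric lemmas}

We use multiplier ideals in the following form. Let $\mathfrak a_1,\mathfrak a_2$ be
nonzero ideals generated by sections of $L^{m_1}$ and $L^{m_2}$. Let $t_1,t_2\ge0$ be
rational. Then
\begin{equation}\label{nadel}
\mathcal J(\mathfrak a_1^{t_1}\mathfrak a_2^{t_2})\otimes L^m
\text{ is globally generated if } m>t_1m_1+t_2m_2+3g.
\end{equation}
Indeed, $K_A$ is trivial, so Nadel's vanishing theorem makes this sheaf $0$-regular for
the very ample bundle $L^3$ (see \cite{La}, \S9.4).

Until the end of paragraph 5.1, $W\subsetneq A$ is an irreducible component of the common
zero set of some sections of $L^\theta$. We write $d$ for its dimension, $r=g-d$ for its
codimension, and $\mathfrak m$ for the maximal ideal of $\mathcal O_{A,W}$.

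\begin{lem}\label{reduced}
The sections of $L^{5g\theta}$ which vanish on $W$ generate $\mathfrak m$.
\end{lem}

\begin{proof}
Let $\mathfrak a$ be the ideal generated by the given sections. It is
$\mathfrak m$-primary at the generic point of $W$. Let $t\le r$ be its log canonical
threshold there. At the threshold the multiplier ideal is proper and radical, so
$\mathcal J(\mathfrak a^t)$ localizes to $\mathfrak m$. Now apply \eqref{nadel}.
\end{proof}

Let $H_W(m)$ be the dimension of the image of $H^0(A,L^m)$ in $H^0(W,L^m)$.

\begin{lem}\label{double}
If $e\ge2$ and $m>ge$, then $H_W(m+e)\le(g+1)H_W(m)$.
\end{lem}

\begin{proof}
Choose $g+1$ sections of $L^e$ without common zero. Their Koszul complex is exact, and
$H^i(A,L^{m-ie})=0$ for $1\le i\le g$. So the map
$H^0(A,L^m)^{g+1}\to H^0(A,L^{m+e})$ is onto.
\end{proof}

\subsection{Choice of the equations}

Let $h>0$, let $n>5g(g+1)\theta$ be a square, and put
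\[ B=nh+h_A+\log n. \]

\begin{prop}\label{equations}
Suppose that every section of $L^n$ vanishing on $W(h)$ vanishes on $W$. Then there are
$f_1,\dots,f_r\in H^0(A,L^n)$ which vanish on $W$, generate $\mathfrak m$, and satisfy
$h(f_j)\le C_1B$.
\end{prop}

\begin{proof}
Let $E=H^0(A,L^n)$, with the basis of Lemma \ref{basis}. Note that $\log\dim E\ll B$. Let
$I\subset E$ be the space of sections vanishing on $W$, and put $H=H_W(n)$.

By hypothesis, $I$ is cut out by evaluation at $H$ points of $W(h)$. By \eqref{product},
each of these linear forms has Weil height at most $nh+h(e_i)\ll B$.

Let $I'$ be the span of the $f\in I$ with $h(f)\le C_1B$, and put $m=\dim I/I'$. We claim
that
\begin{equation}\label{codim}
m<H/(g+1)
\end{equation}
if $C_1$ is large enough. Suppose not. Choose a complement $E'$ of $I'$ in $E$ spanned by
some of the $e_i$. Then $I\cap E'$ has dimension $m$, and is cut out in $E'$ by the same
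$H$ forms. Give $E'$ the standard hermitian structure in its basis. By Hadamard's
inequality, $I\cap E'$ has slope at least $-O(HB/m)$, hence at least $-O(B)$. By (a) and
Lemma \ref{basis}, it contains a nonzero section of height $O(B)$, with a constant
independent of $C_1$. This section is not in $I'$, which is absurd for large $C_1$.

Suppose now that $I'$ does not span $\mathfrak m/\mathfrak m^2$ over the function field
of $W$. By Lemma \ref{reduced}, some $f\in H^0(A,L^{5g\theta})$ vanishing on $W$ has its
class outside the span of $I'$. For $s\in H^0(A,L^{n-5g\theta})$ we have $sf\in I$, and
$sf\in I'$ only if $s$ vanishes on $W$. By Lemma \ref{double},
\[ m\ge H_W(n-5g\theta)\ge H/(g+1), \]
which contradicts \eqref{codim}. So $I'$ spans $\mathfrak m/\mathfrak m^2$, and we choose
the $f_j$ among its generators.
\end{proof}

\section{Multiplicity at the small points}

Keep the hypothesis and the notation of Proposition \ref{equations}. We parametrize $W$
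near a small point at every place, with a lower bound for the product of the radii. This
is a quantitative form of Eisenstein's theorem.

Choose an element $e$ of the basis $(e_i)$ which does not vanish on $W$. Since $L^n$ is
very ample, we can choose $f_{r+1},\dots,f_g$ in this basis so that the $g$ functions
$\varphi_j=f_j/e$ have independent differentials at the generic point of $W$. For a basis
$(\partial_i)$ of invariant vector fields, put
\[ \Delta=e^{2g+1}\det(\partial_i\varphi_j)\in H^0(A,L^{(2g+1)n}). \]
This section is a multiple of $e$, and it does not vanish on $W$. At a point $x\in W$
with $\Delta(x)\ne0$, the functions $t_j=\varphi_j-\varphi_j(x)$ are local coordinates on
$A$, and $W$ is given by $t_1=\dots=t_r=0$.

\begin{prop}\label{mult}
Let $x\in W(h)$ with $\Delta(x)\neq0$. Let $s\in H^0(W,L^{kn})$ be nonzero, with order of
vanishing $T$ at $x$. Then
\[ -h_W(s)\le k(nh+1)+C_2\,TB. \]
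\end{prop}

\begin{proof}
Put $\gamma_v=1$ at the finite places. At the infinite places, let $\gamma_v$ be a
sufficiently large constant depending only on $g$. In order to rescale freely, we extend
each ultrametric $\mathbb C_v$ to a complete field with value group $\mathbb R_{>0}$. This
does not change supremum norms.

\emph{First step: charts.} For each $v$ we define a map from the open unit polydisc to
$A$, sending $0$ to $x$.

At a finite place, take the residue polydisc of $x$ in a Moret-Bailly model to which $x$
extends. On it, $L^n$ has a trivialization of norm $1$.

At an infinite place, take $z\mapsto x+\exp(z/\sqrt n)$, in orthonormal coordinates for
the Riemann form. The pull-back of $L^n$ has a trivialization of norm $e^{-\pi|z|^2/2}$.

Now put
\[ \rho_v=\frac{\|e(x)\|_v}{\gamma_v\|e\|_v},\qquad
a_{j,v}=\frac{\gamma_v\|f_j\|_v}{\|e(x)\|_v}. \]
By the Schwarz lemma, on the open polydisc of radius $\rho_v$ the norm of $e$ equals
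$\|e(x)\|_v$ if $v$ is finite, and is at least $\frac12\|e(x)\|_v$ if $v$ is infinite.
Hence $|t_j|_v\le a_{j,v}$ on this polydisc. By \eqref{product},
\begin{equation}\label{radii}
\sum_vn_v\log\rho_v\ge-O(B),\qquad 0\le\sum_vn_v\log a_{j,v}\le O(B).
\end{equation}

\emph{Second step: inversion.} Rescale the source by $\rho_v$, and each $t_j$ by
$a_{j,v}$. We get an analytic map $\Psi_v$ on the unit polydisc, bounded by $1$, with
$\Psi_v(0)=0$. Let $J_v$ be the absolute value of its Jacobian determinant at $0$.

Translate $(dt_1\wedge\dots\wedge dt_g)(x)$ to a nonzero element $\varpi$ of
$\det t_A^\vee$. Then
\[ J_v=\rho_v^g\,\|\varpi\|_v\prod_ja_{j,v}^{-1} \]
at the finite places, with an extra factor $n^{-g/2}$ at the infinite places. Moreover
$\sum_vn_v\log\|\varpi\|_v=-\widehat{\deg}\,t_{\mathcal A}^\vee$. So (c) and
\eqref{radii} give $\sum_vn_v\log J_v\ge-O(B)$.

The map $\Psi_v$ has an analytic inverse, fixing $0$, on the open polydisc of radius
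$J_v^2/\gamma_v$. At a finite place this is Hensel's lemma. At an infinite place it is the
inverse function theorem, since $\|d\Psi_v(0)^{-1}\|\ll1/J_v$ and the second derivatives
are bounded on the polydisc of radius $1/2$.

Restrict this inverse to $t_1=\dots=t_r=0$. We obtain an analytic parametrization of $W$
near $x$ by $t_{r+1},\dots,t_g$, defined for
\[ |t_j|_v<R_{j,v}:=a_{j,v}J_v^2/\gamma_v. \]
Its whole image lies in $W$, by analytic continuation. The radii are $1$ for almost all
$v$, and $\sum_vn_v\log R_{j,v}\ge-O(B)$.

\emph{Third step: the product formula.} Let $b\,t^\alpha$, with $|\alpha|=T$, be a nonzero
term in the Taylor expansion of $s/e^k$ on $W$. The number $b$ is algebraic. Cauchy's
inequality gives
\[ |b|_v\le\|e(x)\|_v^{-k}\,\sup_W\|s\|_v\,\prod_{j>r}R_{j,v}^{-\alpha_j}, \]
with an extra factor $2^k$ at the infinite places. By the product formula and
\eqref{product},
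\[ 0\le knh+k\log2+h_W(s)+O(TB).\qedhere \]
\end{proof}

\section{Zero lemma and descent}

We now pass from a section of uncontrolled degree and high multiplicity to a divisor of
controlled degree. The principle goes back to Bombieri, Skoda and Waldschmidt; we use it
in the algebraic form introduced by Esnault and Viehweg \cite{EV}. The descent, by
stabilization of base loci, follows an idea of \cite{AV}.

\subsection{Zero lemma}

Consider the following condition on $h>0$ and an integer $\theta\ge2$:
\begin{equation}\label{cond}
\theta h\ge h_A+\log\theta.
\end{equation}
Since $h_A\ge1$, it remains true when $\theta$ increases.

\begin{prop}\label{zero}
There is an integer $C_3\ge2$ with the following property. Assume \eqref{cond}. Let
$W\subsetneq A$ be an irreducible component of the common zero set of some sections of
$L^\theta$, with $\ess(W)\ge4gh$. Then some section of $L^{C_3\theta}$ vanishes on $W(h)$
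but not on $W$.
\end{prop}

\begin{proof}
It suffices to find such a section of degree $O(\theta)$, because $L^m$ is globally
generated for $m\ge2$. Let $n=9(g+1)^2\lceil\sqrt\theta\,\rceil^2$. If a section of $L^n$
works, we are done. Otherwise Propositions \ref{equations} and \ref{mult} apply. By
\eqref{cond}, we have $nh\ge1$ and $B\le2nh$.

Since $\eta(W)/(d+1)\ge4h$, Theorem \ref{zhang} gives, for large $k$, a nonzero
$s\in H^0(W,L^{kn})$ with $h_W(s)\le-3knh$. For large $k$, it extends to a section on $A$,
still denoted by $s$.

Let $S$ be the set of $x\in W(h)$ with $\Delta(x)\ne0$. By Proposition \ref{mult}, $s|_W$
vanishes at every point of $S$ to order at least $T=\lceil k/2C_2\rceil$. Consider
\[ \mathcal J=\mathcal J\bigl((f_1,\dots,f_r)^{\,r-1/T}\cdot(s)^{(d+1)/T}\bigr). \]
At the generic point of $W$, the section $s$ is a unit and the $f_j$ generate
$\mathfrak m$. As $r-1/T<r$, the ideal $\mathcal J$ is trivial there.

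Let $x\in S$. Consider the monomial valuation centred at $x$ with weight $T$ on
$t_1,\dots,t_r$ and weight $1$ on $t_{r+1},\dots,t_g$. Its log discrepancy is $rT+d$. Its
value is $T$ on $(f_1,\dots,f_r)$, and at least $T$ on $s$. Since
\[ (r-1/T)\,T+(d+1)=rT+d, \]
the ideal $\mathcal J$ vanishes at $x$.

By \eqref{nadel}, $\mathcal J\otimes L^m$ is globally generated as soon as
$m>rn+2C_2(d+1)n+3g$. This bound does not involve $k$. So some section $s'$ of degree
$O(n)$ vanishes on $S$ but not on $W$. The product $\Delta s'$ is the required section.
\end{proof}

\subsection{Iteration and descent}

\begin{prop}\label{descent}
Assume \eqref{cond}. Let $X\subsetneq A$ be the common zero set of some sections of
$L^\theta$, and let $V\subset X$ be irreducible. Suppose that $\ess(W)\ge4gh$ for every
irreducible $W$ with $V\subset W\subset X$. Then some section of $L^{C_3^g\theta}$
vanishes on $V(h)$ but not on $V$.
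\end{prop}

\begin{proof}
For $0\le i\le g$, let $Y_i$ be the common zero set of all sections of $L^{C_3^i\theta}$
which vanish on $V(h)$. Then $X\supset Y_0\supset\dots\supset Y_g$. Suppose that
$V\subset Y_g$.

Let $d_i$ be the largest dimension of a component of $Y_i$ containing $V$. We have
$g-1\ge d_0\ge\dots\ge d_g\ge0$, so $d_i=d_{i+1}$ for some $i$. Thus $Y_i$ and $Y_{i+1}$
have a common component $W\supset V$.

Apply Proposition \ref{zero} to $W$, as a component of $Y_i$. It gives a section of
$L^{C_3^{i+1}\theta}$ which vanishes on $W(h)\supset V(h)$ but not on $W$. This
contradicts $W\subset Y_{i+1}$.
\end{proof}

We can now prove the theorems, with $c(g)=(2g)^{-\kappa_0-3}\le c_0(g)/16g$. We use the
fact that a tensor product of two ample line bundles on $A$ is globally generated. It
implies that an effective divisor $Z$ is the common zero set of sections of $L^\theta$ as
soon as $(\theta-2)L-Z$ is nef.

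\begin{proof}[Proof of Theorem \ref{main}]
Let $Z\supset V$ be a hypersurface of degree $\omega(V)$. Put
\[ h=c(g)\frac{\deg A}{\omega(V)},\qquad
u=\max\Bigl\{1,\frac{\omega(V)}{\deg A}\Bigr\},\qquad
\theta=\bigl\lceil C_4\,u\,(h_A+\log\omega(V))\bigr\rceil. \]
For $C_4$ large enough, \eqref{cond} holds and $\theta\ge gu+2$.

The eigenvalues of the class of $Z$ with respect to $L$ are nonnegative, and their sum is
$g\,\omega(V)/\deg A\le gu$. So $(\theta-2)L-Z$ is nef, and $Z$ is the common zero set of
sections of $L^\theta$.

Every irreducible $W$ with $V\subset W\subset Z$ is transverse and has
$\omega(W)\le\omega(V)$. By Proposition \ref{min}, $\ess(W)\ge4gh$. Proposition
\ref{descent} now gives the required divisor, of degree $C_3^g\theta\deg A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Put $h=c(g)/\delta$ and $\theta=\lceil C_4\,\delta\,(h_A+\log\delta)\rceil$. For $C_4$
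large enough, \eqref{cond} holds and $X$ is the common zero set of sections of
$L^\theta$. Take $C(g)$ large enough that $D\ge C_3^g\theta$.

\emph{First step.} Call an irreducible $W\subset X$ \emph{free} if it lies in no coset
contained in $X$. We claim that a free $W$ satisfies $\ess(W)\ge4gh$.

Let $\mu>\ess(W)$ and choose $x\in W(\mu)$. Let $A'$ be the abelian subvariety generated
by $W-x$. Since $x+A'\not\subset X$, one of the divisors defining $X$ does not contain
$x+A'$. So $W-x$ is a proper transverse subvariety of $A'$, with obstruction index at most
$\delta\deg A'$. Its essential minimum is at most $4\mu$. Proposition \ref{min}, applied
to $(A',L|_{A'})$, gives $4\mu\ge c_0(g)/\delta\ge16gh$. This proves the claim.

An irreducible subvariety of $X$ which contains a free one is free. So Proposition
\ref{descent} applies to every free $W$: some divisor in $|C_3^g\theta L|$ contains $W(h)$
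but not $W$.

\emph{Second step.} Give an irreducible $W$ the weight $D^{\dim W}\deg W$. Start from the
family of the $X_i$. Whenever a member is free, replace it by the components of its
intersection with the divisor just found. By Bézout's theorem the total weight does not
increase, and the family still covers $X(h)$. The process stops, because dimensions drop.

Discard the members which miss $X(h)$, and keep only the maximal ones among the others.
Each remaining member $W$ lies in a coset $W'\subset X$ which meets $X(h)$. Translating by
torsion points shows that $W'(h)$ is dense in $W'$. Hence $W'$ lies in a member of the
family, and $W=W'$ by maximality.

The remaining members are therefore cosets, and they are exactly the components of the
closure of $X(h)$. This proves the first inequality.

\emph{Conclusion.} Run the same cutting process from $A$, with the divisors defining $X$
and the weights $\delta^{\dim W}\deg W$. It gives
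$\sum_i\delta^{\dim X_i}\deg X_i\le\delta^g\deg A$. The second inequality follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} F. Amoroso, S. David, Minoration de la hauteur normalisée dans un tore,
\emph{J. Inst. Math. Jussieu} 2 (2003).
\bibitem{AV} F. Amoroso, E. Viada, Small points on subvarieties of a torus,
\emph{Duke Math. J.} 150 (2009).
\bibitem{Bo} J.-B. Bost, Intrinsic heights of stable varieties and abelian varieties,
\emph{Duke Math. J.} 82 (1996).
\bibitem{DP99} S. David, P. Philippon, Minorations des hauteurs normalisées des
sous-variétés des tores, \emph{Ann. Scuola Norm. Sup. Pisa} 28 (1999).
\bibitem{DP02} S. David, P. Philippon, Minorations des hauteurs normalisées des
sous-variétés de variétés abéliennes II, \emph{Comment. Math. Helv.} 77 (2002).
\bibitem{DP07} S. David, P. Philippon, Minorations des hauteurs normalisées des
sous-variétés des puissances des courbes elliptiques, \emph{Int. Math. Res. Pap.} (2007).
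\bibitem{EV} H. Esnault, E. Viehweg, Sur une minoration du degré d'hypersurfaces
s'annulant en certains points, \emph{Math. Ann.} 263 (1983).
\bibitem{Ga1} A. Galateau, Le problème de Bogomolov effectif sur les variétés abéliennes,
\emph{Algebra Number Theory} 4 (2010), 547--598; arXiv:0805.2663.
\bibitem{Ga2} A. Galateau, Une minoration du minimum essentiel sur les variétés
abéliennes, \emph{Comment. Math. Helv.} 85 (2010), 775--812.
\bibitem{GM} A. Galateau, C. Martínez, A bound for the torsion on subvarieties of abelian
varieties, preprint (2017).
\bibitem{GGK} Z. Gao, T. Ge, L. Kühne, The uniform Mordell--Lang conjecture,
arXiv:2105.15085.
\bibitem{Gau} É. Gaudron, Formes linéaires de logarithmes effectives sur les variétés
abéliennes, \emph{Ann. Sci. École Norm. Sup.} 39 (2006).
\bibitem{GR} É. Gaudron, G. Rémond, Corps de Siegel, \emph{J. reine angew. Math.} 726
(2017).
\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
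\bibitem{Mu} D. Mumford, On the equations defining abelian varieties I,
\emph{Invent. Math.} 1 (1966).
\bibitem{Ul} E. Ullmo, Positivité et discrétion des points algébriques des courbes,
\emph{Ann. of Math.} 147 (1998).
\bibitem{Wi19} R. Wilms, On arithmetic intersection numbers on self-products of curves,
arXiv:1903.12159.
\bibitem{Wi26} R. Wilms, A uniform lower bound for the Zhang--Kawazumi invariant and
applications to the Bogomolov conjecture, arXiv:2609.35736.
\bibitem{YZ} X. Yuan, S.-W. Zhang, The arithmetic Hodge index theorem for adelic line
bundles, \emph{Math. Ann.} 367 (2017); arXiv:1304.3538.
\bibitem{Zh95} S.-W. Zhang, Small points and adelic metrics, \emph{J. Algebraic Geom.} 4
(1995).
\bibitem{Zh98} S.-W. Zhang, Equidistribution of small points on abelian varieties,
\emph{Ann. of Math.} 147 (1998).
\end{thebibliography}

\end{document}
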